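\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{que}[thm]{Question}

\newcommand{\Wi}{\widetilde}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\PP{{\mathcal P}}
\def\cd{\operatorname{cd}}
\def\cat{\operatorname{cat}}
\def\In{\operatorname{In}}
\def\Coker{\operatorname{Coker}}

\title{On dualizing modules and dimension functions of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a hyperbolic duality group of dimension three whose dualizing module is not free abelian. This answers a question going back to Bieri and Eckmann. We determine, up to an additive constant, all ways in which the cohomological dimension of a geometrically finite group can depend on the coefficient field. In particular, there is a torsion free hyperbolic group $\Gamma$ of dimension $3$ over $\Q$ and of dimension $2$ over every finite field. We prove that every homomorphism of geometrically finite groups satisfies $\cat=\cd$ after multiplication by the identity of a large power of $\Gamma$.
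\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
A group $\Gamma$ is {\em geometrically finite} if it has a finite classifying complex $B\Gamma$. It is a {\em duality group} of dimension $n$ if there is a $\Gamma$-module $D$, the {\em dualizing module}, with isomorphisms
$$H^i(\Gamma,M)\cong H_{n-i}(\Gamma,D\otimes M)$$
for all $i$, natural in the $\Gamma$-module $M$.
\end{defn}

Duality groups were introduced in 1973 by Bieri and Eckmann, who characterized them by the cohomology with group ring coefficients.

\begin{thm}[\cite{BE}, {\cite[VIII.10]{Br}}]\label{BE}
A geometrically finite group $\Gamma$ is a duality group of dimension $n$ if and only if $H^i(\Gamma,\Z\Gamma)=0$ for $i\ne n$ and $H^n(\Gamma,\Z\Gamma)$ is torsion free. In that case $D=H^n(\Gamma,\Z\Gamma)$.
\end{thm}

For aspherical manifolds, arithmetic groups, and mapping class groups, $D$ is the homology of a wedge of spheres. The following question is as old as the theory (see \cite{BE}, \cite{Bi}, \cite[VIII.10]{Br}).

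\begin{que}\label{q1}
Is the dualizing module always a free abelian group?
\end{que}

The cohomology with group ring coefficients also governs the dimension theory of groups. Let $\PP$ be the set of primes, $\PP_0=\PP\cup\{0\}$, and $\F_0=\Q$. The {\em dimension function} of $\Gamma$ is
$$d_\Gamma(p)=\cd_{\F_p}(\Gamma),\qquad p\in\PP_0.$$
By the theorem of Eilenberg and Ganea~\cite{EG}, the LS-category $\cat\Gamma$ of $B\Gamma$ is $\cd(\Gamma)$. For geometrically finite groups this gives
$$\cat(\Gamma\times\Lambda)=\max_{p\in\PP_0}\,(d_\Gamma(p)+d_\Lambda(p)).$$
So the behavior of the category under products comes down to the next question.

\begin{que}\label{q2}
Which functions are dimension functions of geometrically finite groups?
\end{que}

For compact metric spaces the corresponding problem is solved by Dranishnikov's Realization Theorem~\cite{Dr1}. Geometrically finite groups with nonconstant $d_\Gamma$ were found inside Coxeter groups by Bestvina and Mess~\cite{BM}, Dranishnikov~\cite{Dr2}, and Dicks and Leary~\cite{DL}. The dimensions of those groups are computed from the homology of finitely many finite complexes. Hence they satisfy $d_\Gamma(p)\ge d_\Gamma(0)$, with equality for almost all $p$. Dranishnikov suggested in~\cite{Dr3} that there can be only finitely many exceptional primes for any Markov compactum, a class which is now known to include the boundaries of hyperbolic groups~\cite{Pa}.

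In the first part of this paper we answer Question~\ref{q2} up to an additive constant. The answer involves computability.

\begin{thm}\label{realization}
The dimension function $d$ of a geometrically finite group has the following properties:

(a) $d(p)\le d(0)$ for all but finitely many primes $p$;

(b) for every $n$ the set $\{p\in\PP\mid d(p)\le n\}$ is recursively enumerable.

Conversely, let $d:\PP_0\to\{0,1,2,\dots\}$ satisfy (a) and (b). If $2\max d\le 3\min d$, then $d$ is the dimension function of a finite product of torsion free hyperbolic groups. Thus, $d$ satisfies (a) and (b) if and only if $d+c$ is the dimension function of a geometrically finite group for all large constants $c$.
\end{thm}

The basic case is a torsion free hyperbolic group $\Gamma_\Q$ with
$$\cd_\Q(\Gamma_\Q)=3\qquad\text{and}\qquad\cd_{\F_p}(\Gamma_\Q)=2\ \text{ for every prime } p.$$
We apply this group to the conjecture $\cat\phi=\cd(\phi)$ for homomorphisms. Dranishnikov and Kuanyshov~\cite{DK} proved that conjecture for finitely generated torsion free nilpotent groups and disproved it for geometrically finite groups. De Saha and Dranishnikov~\cite{DD} showed that the counterexample persists after multiplication by the identity of $\Z^n$. No counterexample persists if $\Z$ is replaced by $\Gamma_\Q$.

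\begin{thm}\label{stable}
Let $\phi:G\to H$ be a homomorphism of geometrically finite groups and let $1_n$ be the identity of $(\Gamma_\Q)^n$. If $n>\cd(G)$, then
$$\cat(\phi\times 1_n)=\cd(\phi\times 1_n)=\cd_\Q(\phi)+3n.$$
\end{thm}

In the second part we answer Question~\ref{q1} in the negative.

\begin{thm}\label{duality}
There is a torsion free hyperbolic duality group of dimension $3$ whose dualizing module is, as an abelian group, the direct sum of countably many copies of $\Z\oplus\Z[1/2]$.
\end{thm}

All our groups come from Davis' reflection trick~\cite{Da1}, and we compute their cohomology by the method of~\cite{Da2} and~\cite{DDJO}. The trick is usually applied to carry a property of a group $\pi$ over to a larger group, as in Mess' Poincar\'e duality groups containing $\Z[1/2]$~\cite{Me}. We use it to carry over the relative cohomology of a map $L\to B\pi$. For Theorem~\ref{duality} this is the abelianization map of a knot complement. For Theorem~\ref{realization} the map encodes a Diophantine equation.

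\section{Preliminaries}

Throughout the paper $R$ denotes $\Z$ or one of the fields $\F_p$, $p\in\PP_0$. Unmarked tensor products are over $\Z$.

\subsection{Cohomology with group ring coefficients}
The next proposition is standard (see \cite{Br}, \cite{Dr4}).

\begin{prop}\label{basic}
Let $\Gamma$ and $\Lambda$ be geometrically finite.

(1) $H^*(\Gamma,R\Gamma)=H^*_c(E\Gamma;R)$, where $E\Gamma$ is the universal cover of a finite $B\Gamma$. The top degree in which this group is nonzero is $\cd_R(\Gamma)$.

(2) $d_{\Gamma\times\Lambda}=d_\Gamma+d_\Lambda$.

(3) $\cd(\Gamma)=\max d_\Gamma$.
\end{prop}
\begin{proof}
For (1) see \cite[VIII.6.7, VIII.7.5]{Br}. The K\"unneth formula then gives (2). For (3) let $n=\cd(\Gamma)$. The module $H^n(\Gamma,\Z\Gamma)$ is nonzero and finitely generated, so it has a simple quotient. That quotient is a vector space over some $\F_p$, $p\in\PP_0$. Therefore, $H^n(\Gamma,\F_p\Gamma)=H^n(\Gamma,\Z\Gamma)\otimes\F_p\ne 0$.
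\end{proof}

Let $f:L\to B\pi$ be a cellular map of finite complexes and let $X\supset L$ be its mapping cylinder. We write $\Wi X$ for the universal cover of $X$ and $\Wi L$ for the preimage of $L$ in it. In general $\Wi L$ is not simply connected. We put
$$H^*(f;R\pi)=H^*(X,L;R\pi)=H^*_c(\Wi X,\Wi L;R).$$

\subsection{Davis' reflection trick}\label{trick}
A simplicial complex is {\em flag} if every finite set of pairwise adjacent vertices spans a simplex. It is {\em flag-no-square} if, in addition, every cycle of length four has a diagonal. Both properties pass to full subcomplexes and to covering spaces.

\begin{thm}[Przytycki--\'Swi\k{a}tkowski \cite{PS}]\label{fns}
Every compact polyhedron of dimension at most three has a flag-no-square triangulation.
\end{thm}

Let $L$ be a nonempty finite flag complex, and let $f:L\to B\pi$ be cellular for the barycentric subdivision of $L$. Denote by $S$ the vertex set of $\Wi L$ and by
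$$W=\langle\, S\mid s^2=1,\ \ st=ts\ \text{ for adjacent } s,t\,\rangle$$
the right-angled Coxeter group of $\Wi L$. For $s\in S$ let $\Wi X_s$ be the closed star of $s$ in the barycentric subdivision of $\Wi L$. For $T\subset S$ put $\Wi X^T=\bigcup_{s\in T}\Wi X_s$. For $x\in\Wi X$ the set $S(x)=\{s\mid x\in\Wi X_s\}$ is a simplex of $\Wi L$, possibly empty, and it generates a finite subgroup $W_{S(x)}$. Define
$$\mathcal U=(W\times\Wi X)/\sim,\qquad (w,x)\sim(w',x)\ \text{ if }\ w^{-1}w'\in W_{S(x)}.$$

\begin{thm}[Davis \cite{Da1}, {\cite[Section 11.1]{Da3}}]
The complex $\mathcal U$ is contractible.
\end{thm}

The group $W\rtimes\pi$ acts on $\mathcal U$ with quotient $X$, and the point stabilizers are the conjugates of the groups $W_{S(x)}$. Let $V$ be the vertex set of $L$. The projection $S\to V$ defines a homomorphism $W\rtimes\pi\to(\Z/2)^V$ which is trivial on $\pi$ and injective on all stabilizers. We denote its kernel by $\Gamma(f)$. It acts freely and cocompactly on $\mathcal U$. Hence $\Gamma(f)$ is geometrically finite and, in particular, torsion free.

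Let $\ell$ be the word length on $W$ and $\In(w)=\{s\in S\mid \ell(ws)<\ell(w)\}$. We recall that $\In(w)$ is a simplex of $\Wi L$, empty only for $w=1$, and that $w$ is the unique longest element of the coset $wW_{\In(w)}$ \cite[Chapter 4]{Da3}.

\subsection{The LS-category of homomorphisms}\label{ganea}
For a homomorphism $\phi:G\to H$, the number $\cat\phi$ is the least $m$ such that $BG$ has a cover by $m+1$ open sets on which the induced map $BG\to BH$ is nullhomotopic. Equivalently, it is the least $m$ such that this map lifts to the $m$-th Ganea fibration over $BH$~\cite{CLOT}. The fiber of that fibration is homotopy equivalent to the join of $m+1$ copies of $H$, that is, to a wedge of $m$-spheres.

The number $\cd_R(\phi)$ is the largest $m$ such that $\phi^*:H^m(H,M)\to H^m(G,M)$ is nonzero for some $RH$-module $M$. We write $\cd=\cd_\Z$. Always $\cd_\Q(\phi)\le\cd(\phi)\le\cat\phi$~\cite{DK}. For homomorphisms of geometrically finite groups De Saha and Dranishnikov~\cite{DD} proved the formula
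\begin{equation}\label{product}
\cd_\Q(\phi\times\psi)=\cd_\Q(\phi)+\cd_\Q(\psi).
\end{equation}

\section{Reduction to maps of polyhedra}

We keep the notation of Section~\ref{trick}. For a closed simplex $\sigma$ of $\Wi L$ put
$$H^*_\sigma=H^*(\Wi L,\Wi L\setminus\sigma;R),$$
with $H^*_\emptyset=0$. The first assertion of the next lemma is Davis' formula~\cite{Da2}. Since $S$ is infinite and $\Wi X$ is noncompact in our applications, we include a proof, following~\cite{DDJO}.

\begin{lemm}\label{formula}
Let $\Gamma=\Gamma(f)$. There is an isomorphism of $R$-modules
$$H^j(\Gamma,R\Gamma)\cong\bigoplus_{w\in W}D^j_{\In(w)},\qquad\text{where}\quad D^j_\sigma=H^j_c(\Wi X,\Wi X^{S-\sigma};R).$$
For every simplex $\sigma$ there is an exact sequence
$$\cdots\to H^{j-1}_\sigma\to H^j(f;R\pi)\to D^j_\sigma\to H^j_\sigma\to H^{j+1}(f;R\pi)\to\cdots.$$
In particular, the summand with $w=1$ is $H^j(f;R\pi)$.
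\end{lemm}
\begin{proof}
For a simplex $T$ of $\Wi L$, possibly empty, let $A^T$ be the $R$-module of finitely supported functions $W\to R$ which are invariant under right multiplication by $W_T$. Let $b_w$ be the characteristic function of the coset $wW_{\In(w)}$.

{\em Claim.} The functions $b_w$ with $T\subset\In(w)$ form a basis of $A^T$.

These functions lie in $A^T$. They are linearly independent, since $w$ is the unique longest element in the support of $b_w$. Let $0\ne a\in A^T$ and let $w$ have maximal length in the support of $a$. For $s\in T$ the element $ws$ is also in the support, so $\ell(ws)<\ell(w)$. Thus, $T\subset\In(w)$. Subtracting $a(w)b_w$ from $a$ removes $w$ from the support and adds only shorter elements. The claim follows by induction.

The set $S(x)$ is constant on each open cell $c$ of $\Wi X$; denote it by $S(c)$. The cells of $\mathcal U$ over $c$ are indexed by $W/W_{S(c)}$. Hence a finitely supported cochain on $\mathcal U$ is a finite sum $\sum a_c\otimes c^*$ with $a_c\in A^{S(c)}$, and the coboundary acts on the second factor only. The inclusion $S(c)\subset\In(w)$ holds exactly when $c$ is not a cell of $\Wi X^{S-\In(w)}$. By the claim we obtain a decomposition of cochain complexes
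$$C^*_c(\mathcal U;R)=\bigoplus_{w\in W}b_w\otimes C^*_c(\Wi X,\Wi X^{S-\In(w)};R).$$
Together with Proposition~\ref{basic}(1) this proves the first assertion.

The exact sequence is that of the triple $(\Wi X,\Wi L,\Wi X^{S-\sigma})$. Indeed, only finitely many cells of $\Wi L$ lie outside $\Wi X^{S-\sigma}$, so compact supports play no role for the pair $(\Wi L,\Wi X^{S-\sigma})$. Both $\Wi X^{S-\sigma}$ and $\Wi L\setminus\sigma$ deformation retract onto the full subcomplex spanned by $S-\sigma$. Therefore, the cohomology of this pair is $H^*_\sigma$.
\end{proof}

\begin{lemm}\label{hyperbolic}
If $\pi$ is hyperbolic and $L$ is flag-no-square, then $\Gamma(f)$ is hyperbolic.
\end{lemm}
\begin{proof}
First we show that the Cayley graph of $(W,S)$ is hyperbolic. It is the 1-skeleton of the Davis complex $\Sigma$, a simply connected cubical complex all of whose vertex links are $\Wi L$. Give each cube the metric of a regular hyperbolic cube with a small edge length $\epsilon$. This defines piecewise spherical metrics on $\Wi L$ and $L$. By Gromov's no-square criterion (\cite[4.2.C]{Gro}, \cite[Appendix I.6]{Da3}), the finite complex $L$ is CAT(1) for small $\epsilon$. Its cover $\Wi L$ is then locally CAT(1) and has no closed geodesics shorter than $2\pi$, so it is CAT(1) as well. Hence $\Sigma$ is CAT($-1$) \cite[Chapter II.5]{BH}. Since $\Sigma$ has finitely many shapes of cells, it is quasi-isometric to its 1-skeleton \cite[I.7.45]{BH}.

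It follows \cite[III.H.2.7]{BH} that there is a constant $C$ such that a word of length $n$ in $S^{\pm1}$ which is trivial in $W$ is a product of at most $Cn$ conjugates of trivial words of length at most $C$. A trivial word in a right-angled Coxeter group can be reduced to the empty word by commutations and cancellations. So each of these short words is a product of a bounded number of conjugates of the defining relators. Thus, the presentation of $W$ satisfies a linear isoperimetric inequality.

The group $\pi$ acts freely on $S$. Let $S_0$ be a finite set of orbit representatives. Then $\pi\ast F(S_0)=F(S)\rtimes\pi$, where $F(\,\cdot\,)$ denotes the free group. The relators of $W$ fall into finitely many $\pi$-orbits, so they give a finite presentation of $W\rtimes\pi$ relative to $\pi$. A word of length $n$ in the alphabet $\pi\cup S_0^{\pm1}$ which is trivial in $W\rtimes\pi$ is equal in $F(S)\rtimes\pi$ to a word of length at most $n$ in $S^{\pm1}$ which is trivial in $W$. Hence the relative Dehn function is linear. This means that $W\rtimes\pi$ is hyperbolic relative to $\pi$. A finitely generated group which is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{Os}. Finally, $\Gamma(f)$ has finite index in $W\rtimes\pi$.
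\end{proof}

\section{Dimension functions of groups}

\begin{prop}\label{necessary}
The dimension function of a geometrically finite group $\Gamma$ satisfies conditions (a) and (b) of Theorem~\ref{realization}.
\end{prop}
\begin{proof}
Let $\partial:C_{n+1}\to C_n$ be the boundary map in the cellular chain complex of $E\Gamma$. It is a finite matrix over $\Z\Gamma$. The inequality $d_\Gamma(p)\le n$ holds if and only if the cokernel of $\partial$ over $\F_p\Gamma$ is projective. This happens if and only if there is a matrix $h$ over $\F_p\Gamma$ with
$$\partial h\partial=\partial.$$
A solution over $\Q\Gamma$ has finitely many denominators, so it can be reduced modulo almost every prime. This gives (a). Since $\Gamma$ is finitely presented, the equalities between words that hold in $\Gamma$ can be enumerated. Hence so can the pairs $(p,h)$ that solve the equation. This gives (b).
\end{proof}

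For the converse we encode a set of primes first in a ring, then in a module, and then in a group. Rings are associative with unit.

\begin{lemm}\label{ring}
For every recursively enumerable set $E\subset\PP$ there is a finitely presented ring $A$ such that, for $p\in\PP_0$,
$$A\otimes\F_p=0\iff p\in E.$$
\end{lemm}
\begin{proof}
By the theorem of Davis, Putnam, Robinson, and Matiyasevich~\cite{Ma} there is a nonzero integral polynomial $P$ in $m+1$ variables with
$$E=\{\nu_0\mid \nu=(\nu_0,\dots,\nu_m)\in\Z^{m+1},\ P(\nu)=0\}.$$
Let $N$ be the group of permutations of $\Z^{m+1}\times\Z$ generated by
$$t^\mu(\nu,j)=(\nu+\mu,j)\qquad\text{and}\qquad c_Q(\nu,j)=(\nu,j+Q(\nu)),$$
where $\mu\in\Z^{m+1}$ and $Q$ runs over the integral polynomials of degree at most $\deg P$. We have
$$t^{-\mu}c_Qt^\mu=c_{Q(\,\cdot\,+\mu)}.$$
So $N$ is a semidirect product of two finitely generated abelian groups, and hence it is finitely presented. Let $t_0,\dots,t_m$ be the standard generators of the group $\{t^\mu\}$.

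We obtain $A$ from $\Z N$ by adjoining noncommuting generators $x,y,z,u,a,b$ and the following finitely many relations:
\begin{enumerate}
\item[(i)] $xt_0=t_0(x+1)$, and $xt_i=t_ix$ for $i>0$;
\item[(ii)] $xu=0$, and $c_Qu=u$ for each nonconstant monic monomial $Q$ of degree at most $\deg P$;
\item[(iii)] $yx+z(c_P-1)=1$;
\item[(iv)] $aub=1$.
\end{enumerate}

Suppose that $p\in E$, and choose $\nu$ with $P(\nu)=0$ and $\nu_0=p$. By (i) and (ii),
$$xt^\nu u=t^\nu(x+p)u=p\,t^\nu u.$$
The polynomial $P(\,\cdot\,+\nu)$ has no constant term, so $c_Pt^\nu u=t^\nu c_{P(\,\cdot\,+\nu)}u=t^\nu u$. Multiplying (iii) on the right by $t^\nu u$ we get $t^\nu u=p\,yt^\nu u$. Now (iv) gives $1=p\,at^{-\nu}yt^\nu ub$. Thus, $A\otimes\F_p=0$.

Suppose that $p\in\PP_0\setminus E$. Let $V$ be the $\F_p$-vector space with basis $\Z^{m+1}\times\Z$, and let $V_\nu$ be the span of $\{\nu\}\times\Z$. We extend the action of $N$ on $V$ to $A$. Let $x$ act on $V_\nu$ as multiplication by $\nu_0$, and let $u$ be the projection of $V=\bigoplus V_\nu$ onto $V_0$. Then (i) and (ii) hold. Since $V_0\cong V$, we can choose $a$ and $b$ satisfying (iv).

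Operators $y$ and $z$ satisfying (iii) exist provided that the map
$$(x,\,c_P-1):V\to V\oplus V$$
is injective. Both of its components preserve each $V_\nu$, so it suffices to check this on $V_\nu$. If $P(\nu)\ne 0$, then $c_P$ acts on $V_\nu$ as a nontrivial shift, and $c_P-1$ is injective there. If $P(\nu)=0$, then $\nu_0$ is a prime different from $p$, and $x$ is injective there. Thus, $V$ is a nonzero module over $A\otimes\F_p$.
\end{proof}

\begin{defn}
A nonempty set $U\subset\PP_0$ is {\em admissible} if either $U$ is a finite set of primes, or $0\in U$ and $\PP\setminus U$ is recursively enumerable.
\end{defn}

\begin{lemm}\label{module}
For every admissible set $U$ there are a hyperbolic group $\pi$ with a finite $B\pi$ of dimension at most two and a finitely presented right $\Z\pi$-module $M$ such that
$$M\otimes\F_p\ne0\iff p\in U.$$
\end{lemm}
\begin{proof}
If $U$ is a finite set of primes with product $q$, take $\pi=\Z$ and $M=\Z\pi/q\Z\pi$.

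Otherwise let $A$ be the ring of Lemma~\ref{ring} for $E=\PP\setminus U$, and let $M$ be the ring of $2\times 2$ matrices over $A$. Then $M\otimes\F_p\ne0$ exactly for $p\in U$. The ring $M=\operatorname{Mat}_2(\Z)\otimes A$ is finitely presented. It is generated by finitely many units, namely by the elementary matrices whose off-diagonal entry is $1$ or a generator of $A$. Hence $M=\Z F/J$, where $F$ is a finitely generated free group and $J$ is finitely generated as a two-sided ideal.

The group $F\times F$ acts on $\Z F$ by $r\cdot(g,h)=g^{-1}rh$. This is the permutation module on the cosets of the diagonal subgroup. It is finitely presented because the diagonal is finitely generated. Since $J$ is a finitely generated submodule, $M$ is a finitely presented $\Z[F\times F]$-module.

By Rips' construction~\cite{Ri} there is an epimorphism $\pi\to F\times F$ with finitely generated kernel, where $\pi$ is a torsion free finitely presented $C'(1/6)$ group. Such a group is hyperbolic and its presentation complex is aspherical. If $g_1,\dots,g_k$ generate the kernel, then $\Z[F\times F]=\Z\pi/\sum(g_i-1)\Z\pi$. Therefore, $M$ is finitely presented over $\Z\pi$.
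\end{proof}

\begin{thm}\label{three}
For every admissible set $U$ there is a torsion free hyperbolic group $\Gamma_U$ with
$$d_{\Gamma_U}(p)=\begin{cases}3&\text{if } p\in U,\\ 2&\text{if } p\in\PP_0\setminus U.\end{cases}$$
\end{thm}
\begin{proof}
Take $\pi$ and $M$ from Lemma~\ref{module}. Write $M$ as the cokernel of a matrix $\delta:(\Z\pi)^k\to(\Z\pi)^l$ with entries $\delta_{ji}=\sum_g n_{ji}(g)g$. Let $K$ be obtained from the wedge of $B\pi$ with $k$ circles $e_1,\dots,e_k$ by attaching $l$ two-cells along the words
$$r_j=\prod_i\prod_{g\in\pi} g\,e_i^{\,n_{ji}(g)}g^{-1},$$
where the factors are taken in any order. These words become trivial when the circles are collapsed. So the collapsing map extends to a retraction $f:K\to B\pi$. The cellular cochain complex of the pair $(K,B\pi)$ with coefficients in $R\pi$ is $\delta:(R\pi)^k\to(R\pi)^l$, in degrees one and two. Since $f$ is a retraction, $H^j(f;R\pi)\cong H^{j-1}(K,B\pi;R\pi)$. Thus,
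$$H^3(f;R\pi)=M\otimes R\qquad\text{and}\qquad H^j(f;R\pi)=0\ \text{ for } j>3.$$

By Theorem~\ref{fns} we may replace $K$ by a homotopy equivalent flag-no-square complex $L$ of dimension two. Let $\Gamma=\Gamma(f)$. It is hyperbolic by Lemma~\ref{hyperbolic}. We have $H^j_\sigma=0$ for $j\ge3$ and all $\sigma$. By Lemma~\ref{formula}, $H^j(\Gamma,R\Gamma)=0$ for $j>3$, and $H^3(\Gamma,R\Gamma)$ is a direct sum of quotients of $M\otimes R$, one of which is $M\otimes R$ itself. Hence $d_\Gamma(p)=3$ for $p\in U$ and $d_\Gamma(p)\le2$ otherwise.

Since $U\ne\emptyset$, the group $\Gamma$ is not free. By Swan's theorem~\cite{Sw}, a torsion free group of cohomological dimension at most one over a field is free. Therefore, $d_\Gamma(p)\ge2$ for all $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{realization}]
The conditions are necessary by Proposition~\ref{necessary}. Suppose that $d$ satisfies them. By (a) it is bounded. Let $m=\min d$ and $n=\max d$, and assume that $2n\le3m$. For $m<j\le n$ consider the nonempty set
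$$U_j=\{p\in\PP_0\mid d(p)\ge j\}.$$
If $j>d(0)$, then $U_j$ is a finite set of primes by (a). If $j\le d(0)$, then $0\in U_j$ and $\PP\setminus U_j$ is recursively enumerable by (b). So all $U_j$ are admissible. By Proposition~\ref{basic}(2), the dimension function of
$$\Z^{3m-2n}\times\Gamma_{U_{m+1}}\times\dots\times\Gamma_{U_n}$$
takes at $p$ the value $(3m-2n)+2(n-m)+(d(p)-m)=d(p)$.

For the last assertion, note that (a) and (b) are not affected by adding a constant, and that $2(n+c)\le3(m+c)$ for $c\ge 2n-3m$.
\end{proof}

We put $\Gamma_\Q=\Gamma_{\{0\}}$. For a torsion free hyperbolic group the Bestvina--Mess formula~\cite{BM} reads $\dim_R\partial\Gamma=\cd_R(\Gamma)-1$. It gives the following.

\begin{cor}
The boundary of $\Gamma_\Q$ satisfies $\dim_\Q\partial\Gamma_\Q=2$ and $\dim_{\F_p}\partial\Gamma_\Q=1$ for every prime $p$.
\end{cor}

In the terminology of~\cite{Dr3} this compactum is $p$-singular for all $p$, and by~\cite{Pa} it is a Markov compactum.

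\begin{rmk}
By Swan's theorem, a dimension function with $\min d\le 1$ is constant. So Theorem~\ref{realization} gives the complete list of dimension functions of geometrically finite groups with $\cd\le3$. It does not decide which functions with $\min d\ge 2$ and $2\max d>3\min d$ occur without adding a constant.
\end{rmk}

\section{Stabilization of homomorphisms}

\begin{lemm}\label{obstruction}
Let $\psi:G\to H$ be a homomorphism of a geometrically finite group $G$, and let $m=\cd_\Q(\psi)\ge2$. Suppose that $\cd(G)\le2m-1$ and $d_G(p)<m$ for every prime $p$. Then $\cat\psi=\cd(\psi)=m$.
\end{lemm}
\begin{proof}
A $G$-module $T$ which is a torsion abelian group is a directed union of submodules of finite exponent. Each of these has a finite filtration whose quotients are $\F_pG$-modules for various primes $p$. The cohomology of the finite complex $BG$ commutes with directed unions. Hence
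\begin{equation}\label{torsion}
H^j(G,T)=0\quad\text{for } j\ge m.
\end{equation}

It suffices to lift the map $BG\to BH$ to the $m$-th Ganea fibration. Its fiber $Y$ is a wedge of $m$-spheres. The primary obstruction is $\psi^*(\kappa)$ for some class $\kappa\in H^{m+1}(H,I)$, where the module $I=\pi_m(Y)$ is free abelian. By (\ref{torsion}), $H^m(G,I\otimes\Q/\Z)=0$. So the homomorphism
$$H^{m+1}(G,I)\to H^{m+1}(G,I\otimes\Q)$$
is injective. It takes $\psi^*(\kappa)$ to zero because $\cd_\Q(\psi)=m$. Thus, the primary obstruction vanishes.

The higher obstructions lie in the groups $H^{j+1}(G,\pi_j(Y))$ with $j>m$. For $j\le2m-2$ the group $\pi_j(Y)$ is a direct sum of copies of $\pi_j(S^m)$, which is finite by Serre's theorem. Then the obstruction group is zero by (\ref{torsion}). For $j\ge2m-1$ it is zero since $j+1>\cd(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
By (\ref{product}),
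$$m=\cd_\Q(\phi\times1_n)=\cd_\Q(\phi)+3n\ge3n.$$
Let $G'=G\times(\Gamma_\Q)^n$. For every prime $p$ we have $d_{G'}(p)\le\cd(G)+2n<m$. Also $\cd(G')\le\cd(G)+3n<4n\le2m-1$. Lemma~\ref{obstruction} completes the proof.
\end{proof}

\section{Counterexample}

Let $K\subset S^3$ be a tame knot with a Seifert matrix $V$, and let $\Lambda=\Z[t,t^{-1}]$. We recall \cite[Chapter 6]{Li} that the reduced homology of the infinite cyclic cover of $S^3\setminus K$ is concentrated in degree one. There it is the {\em Alexander module}
$$A_K=\Coker(tV-V^T:\Lambda^{2g}\to\Lambda^{2g}).$$
The determinant of $tV-V^T$ equals $1$ at $t=1$. So this matrix is injective over $\Z$ and modulo every prime. It follows that $A_K$ is a torsion free abelian group.

\begin{lemm}\label{exterior}
There is a compact orientable 3-manifold $L$, homotopy equivalent to $S^3\setminus K$, with a flag-no-square triangulation in which $\partial L$ is a full subcomplex.
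\end{lemm}
\begin{proof}
Attach a cone to the boundary torus of the exterior of $K$. By Theorem~\ref{fns} the resulting polyhedron $\widehat L$ has a flag-no-square triangulation. The cone point $v$ is the only non-manifold point of $\widehat L$, so it is a vertex. Let $L$ be the full subcomplex spanned by the other vertices. It is flag-no-square, and it is a deformation retract of $\widehat L\setminus v\cong S^3\setminus K$.

The link in $\widehat L$ of any vertex other than $v$ is a 2-sphere. Its link in $L$ is the same sphere if the vertex is not adjacent to $v$, and is a disk otherwise. Hence $L$ is a 3-manifold whose boundary is the link of $v$. The link of a vertex in a flag complex is a full subcomplex.
\end{proof}

Let $\pi=\Z$, so that $\Z\pi=\Lambda$, and let $f:L\to S^1=B\pi$ induce the abelianization of the knot group.

\begin{prop}\label{knot}
The map $f$ has the following properties, where $R=\Z$:

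(a) $H^j(f;\Z\pi)=0$ for $j\ne3$, and $H^3(f;\Z\pi)\cong A_K$ as an abelian group.

(b) If a simplex $\sigma$ of $\Wi L$ meets $\partial\Wi L$, then $H^*_\sigma=0$.

(c) If a nonempty simplex $\sigma$ does not meet $\partial\Wi L$, then $H^j_\sigma=0$ for $j\ne3$ and $H^3_\sigma=\Z$.
\end{prop}
\begin{proof}
(a) The space $\Wi X$ is contractible and $\Wi L$ is the infinite cyclic cover of $L$. So $C_*(\Wi X,\Wi L)$ is a bounded complex of free $\Lambda$-modules whose only homology is $A_K$ in degree two. Hence it is chain homotopy equivalent to the resolution $tV-V^T:\Lambda^{2g}\to\Lambda^{2g}$, placed in degrees three and two. The dual complex is $tV^T-V:\Lambda^{2g}\to\Lambda^{2g}$, in degrees two and three. This map is injective. The substitution $t\mapsto t^{-1}$ turns it into $-t^{-1}(tV-V^T)$. Therefore, its cokernel is isomorphic to $A_K$ as an abelian group.

(b), (c) By Lefschetz duality in a regular neighborhood of $\sigma$,
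$$H^j_\sigma\cong H_{3-j}(\sigma,\sigma\cap\partial\Wi L).$$
Since $\partial\Wi L$ is a full subcomplex, the intersection $\sigma\cap\partial\Wi L$ is either a face of $\sigma$ or empty.
\end{proof}

\begin{thm}\label{all knots}
For every tame knot $K$ there is a torsion free hyperbolic duality group of dimension $3$ whose dualizing module is, as an abelian group, the direct sum of countably many copies of $\Z\oplus A_K$.
\end{thm}
\begin{proof}
Let $\Gamma=\Gamma(f)$. It is geometrically finite, and it is hyperbolic by Lemma~\ref{hyperbolic}. We apply Lemma~\ref{formula} with $R=\Z$. By Proposition~\ref{knot}, $D^j_\sigma=0$ for $j\ne3$ and all $\sigma$, and there are exact sequences
$$0\to A_K\to D^3_\sigma\to H^3_\sigma\to0.$$
The group $H^3_\sigma$ is $0$ or $\Z$, so $D^3_\sigma$ is $A_K$ or $A_K\oplus\Z$. The second case occurs for $\sigma=\In(s)=\{s\}$ whenever $s$ is an interior vertex of $\Wi L$. There are infinitely many such vertices, since $\partial L$ is a proper full subcomplex of $L$. The group $W$ is countable. Thus,
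$$H^j(\Gamma,\Z\Gamma)=0\ \text{ for } j\ne3\qquad\text{and}\qquad H^3(\Gamma,\Z\Gamma)\cong\bigoplus_{i=1}^\infty(\Z\oplus A_K).$$
The last group is torsion free, and Theorem~\ref{BE} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{duality}]
Every integral matrix $V$ with $\det(V-V^T)=1$ is a Seifert matrix of a knot. Take a knot $K$ with
$$V=\begin{pmatrix}0&2\\1&0\end{pmatrix},\qquad tV-V^T=\begin{pmatrix}0&2t-1\\t-2&0\end{pmatrix},$$
for example the knot $9_{46}$. Then
$$A_K=\Lambda/(2t-1)\oplus\Lambda/(t-2)\cong\Z[1/2]\oplus\Z[1/2],$$
and the result follows from Theorem~\ref{all knots}. The dualizing module contains nonzero elements divisible by all powers of $2$, so it is not free abelian.
\end{proof}

\begin{cor}
For every $n\ge3$ there is a geometrically finite duality group of dimension $n$ whose dualizing module is not free abelian.
\end{cor}
\begin{proof}
Multiply the group of Theorem~\ref{duality} by $\Z^{n-3}$. This shifts the cohomology with group ring coefficients by $n-3$.
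\end{proof}

\begin{rmk}
For hyperbolic groups the dimension three is the least possible. Duality groups of dimension one are free, and their dualizing modules are free abelian. The dualizing module of a hyperbolic duality group $\Gamma$ of dimension two is $\check H^1(\partial\Gamma;\Z)$, and $\partial\Gamma$ is a Peano continuum (\cite{BM}, \cite{Swa}). The first \v Cech cohomology group of a Peano continuum is free abelian. Our method does not settle Question~\ref{q1} for general groups of dimension two.
\end{rmk}

\end{document}
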